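\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\title[The Dirichlet problem for nonlocal Isaacs operators]{The Dirichlet problem for nonlocal Isaacs operators with H\"older continuous kernels}
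\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much H\"older continuity of the kernels is needed for uniqueness in the Dirichlet problem for uniformly elliptic nonlocal Isaacs operators of order $\alpha\in(1,2)$ in $\R^d$. The critical exponent is $\min\{1-1/\alpha,\,d/(2d+1)\}$. Above it the comparison principle holds. Below it we construct two viscosity solutions with the same complement data. For second order Isaacs equations the method lowers the exponent $1/2$ of Ishii and Lions to $d/(2d+1)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open and bounded. The Dirichlet problem for the classical Isaacs equation reads
\begin{equation}\label{eq:local}
\sup_i\inf_j\big\{-\tr\big(A^{ij}(x)D^2u\big)-f^{ij}(x)\big\}=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega,
\end{equation}
where $i,j$ range over arbitrary sets and the matrices $A^{ij}$ are uniformly elliptic. The equation is neither convex nor concave, and its solutions are understood in the viscosity sense. Ishii and Lions \cite{IL90} proved that they are unique if the $A^{ij}$ are uniformly H\"older continuous with an exponent larger than $1/2$. What happens for small exponents is a long-standing question.

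In this article we answer the corresponding question for nonlocal operators. Fix $\alpha\in(1,2)$ and set
\[
\cL^{ij}u(x)=\int_{\R^d}\big(u(x)-u(x+h)+\nabla u(x)\cdot h\big)\frac{a^{ij}(x,h)}{|h|^{d+\alpha}}\dd h .
\]
We study the problem
\begin{equation}\label{eq:D}\tag{D}
\cI u:=\sup_i\inf_j\big\{\cL^{ij}u-f^{ij}\big\}=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\complement\Omega .
\end{equation}
The functions $a^{ij}$ are measurable and need not be even in $h$. We assume that there are positive numbers $\lambda,\Lambda,H,\gamma$ and a modulus of continuity $\omega$ such that for all $i,j,x,y,h$
\begin{gather}
\lambda\le a^{ij}(x,h)\le\Lambda,\label{eq:E}\tag{E}\\
|a^{ij}(x,h)-a^{ij}(y,h)|\le H|x-y|^\gamma,\label{eq:H}\tag{H$_\gamma$}\\
|f^{ij}(x)|\le H,\qquad |f^{ij}(x)-f^{ij}(y)|\le\omega(|x-y|).\label{eq:F}\tag{F}
\end{gather}
For which $\gamma$ do these conditions imply that \eqref{eq:D} has at most one solution? The threshold turns out to be
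\begin{equation}\label{eq:gammastar}
\gamma_*=\min\Big\{1-\frac1\alpha,\ \frac{d}{2d+1}\Big\}.
\end{equation}
The comparison principle holds for $\gamma>\gamma_*$ (Theorem~\ref{thm:comparison}), and uniqueness can fail for every $\gamma<\gamma_*$ (Theorem~\ref{thm:counter}). We also prove uniqueness for \eqref{eq:local} when $\gamma>d/(2d+1)$ (Theorem~\ref{thm:local}).

\begin{example}
Let $\Omega$ be the unit ball in $\R^3$ and $7/4\le\alpha<2$, so that $\gamma_*=3/7$. If the kernels are H\"older continuous with exponent $0.43$, then \eqref{eq:D} has at most one solution, however large $\Lambda/\lambda$ is. For the exponent $0.42$ there are kernels for which \eqref{eq:D}, with $f^{ij}=0$ and smooth $g$, has two solutions of class $C^1$.
\end{example}

Our argument has a parallel in the treatment of the linear problem by Felsinger, Kassmann and Voigt \cite{FKV15}. There the troublesome part of the kernel $k$ is the difference $k(x,y)-k(y,x)$, and it is absorbed into the nonnegative energy of the symmetric part. The energy controls the function through a Poincar\'e-Friedrichs inequality, which is proved by breaking long jumps into chains of short ones, following \cite{DK11}. Both steps have analogues for viscosity solutions. After doubling the variables, the troublesome part is $a^{ij}(x,h)-a^{ij}(y,h)$. Ellipticity supplies a nonnegative quantity that replaces the energy, and chains of short jumps bound the increments of the solution by this quantity, up to a remainder (Lemma~\ref{lem:PF}). This yields the exponent $1-1/\alpha$. The exponent $d/(2d+1)$ needs a further idea. Since $\cI$ is almost homogeneous, a subsolution $u$ may be replaced by $(1+\tau)u+q\cdot x$, and for a suitable choice of $(q,\tau)$ the remainder can be absorbed too.

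We now turn to earlier work. Existence of solutions for uniformly elliptic nonlocal equations does not require a comparison principle, see \cite{Mou17}. Comparison is well understood for operators of order at most one \cite{Say91} and for operators in L\'evy-It\^o form \cite{JK06,BI08}. Guillen, Mou and \'Swi\k{e}ch \cite{GMS19} point to the remaining case, to which \eqref{eq:D} belongs, as an important open question. The results closest to ours are those of \cite{GMS19} and of Mou and \'Swi\k{e}ch \cite{MS15}, where regularity of a solution makes up for a lack of regularity of the kernels. A direct estimate of the difference of two kernels gives uniqueness among solutions of class $C^\beta$ if $\gamma>\alpha-\beta$. The regularity theory for Isaacs operators \cite{CS11,Kri13} provides only some $\beta>1$ that depends on $\Lambda/\lambda$. As far as we know, no exponent below $\alpha-1$ was known to suffice for all kernels as above, and no counterexample with H\"older continuous kernels was known. Linear and convex operators behave differently, see \cite{BT09,Ser15}. For \eqref{eq:local}, the improvements of the exponent $1/2$ that we are aware of also depend on the ellipticity constants, see \cite{Kry18}.

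Several further ideas in our proofs have appeared before. Lemma~\ref{lem:PF} plays the role of a matrix inequality in \cite{IL90}, and the perturbation by linear functions goes back to Jensen \cite{Jen88}. In the counterexample we construct the solutions first and the operator afterwards, as Nadirashvili and Vl\u{a}du\c{t} do for singular solutions of second order equations, see \cite{NTV14}. The covering argument in Lemma~\ref{lem:extrema} resembles the blenders of \cite{BD96}.

Section~\ref{sec:setup} introduces viscosity solutions and the Poincar\'e-Friedrichs inequality. Section~\ref{sec:comparison} contains the comparison principle and Section~\ref{sec:counter} the counterexample. Second order equations are treated in Section~\ref{sec:local}. In Section~\ref{sec:examples} we tabulate some exponents and list what remains open.

\section{Viscosity solutions and their increments}\label{sec:setup}

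We write $\nu(\mathrm{d}h)=|h|^{-d-\alpha}\dd h$ and denote the norm of $L^1(\nu)$ by $\|\cdot\|$. The positive and negative parts of $\Phi$ are $\Phi^\pm\ge0$. The \emph{increment} of $u$ at $x$ is the function $\delta u(x)$ given by
\[
\delta u(x,h)=u(x+h)-u(x)-\nabla u(x)\cdot h .
\]
The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ denotes a two-sided bound with such constants.

\subsection{Viscosity formulation of the Dirichlet problem}

For $\Phi\in L^1(\nu)$ put
\[
\cI(x,\Phi)=\sup_i\inf_j\Big\{-\int\Phi(h)\,a^{ij}(x,h)\,\nu(\mathrm{d}h)-f^{ij}(x)\Big\},
\]
so that $\cI u(x)=\cI(x,\delta u(x))$. Conditions \eqref{eq:E}, \eqref{eq:H} and \eqref{eq:F} imply
\begin{align}
\cI(x,\Phi)-\cI(x,\Psi)&\ge\lambda\|\Psi-\Phi\|\qquad\text{if }\Phi\le\Psi,\label{eq:mono}\\
|\cI(x,\Phi)-\cI(y,\Psi)|&\le\Lambda\|\Phi-\Psi\|+H|x-y|^\gamma\|\Phi\|+\omega(|x-y|),\label{eq:cont}\\
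|\cI(x,s\Phi)-s\,\cI(x,\Phi)|&\le H|s-1|\qquad\text{for }s>0.\label{eq:hom}
\end{align}

\begin{defi}
Let $b\in\R$. A bounded upper semicontinuous function $u:\R^d\to\R$ satisfies $\cI u\le b$ in $\Omega$ if the following holds. Whenever $x\in\Omega$, $\varphi\in C^2(\overline{B}_\rho(x))$, $\varphi\ge u$ and $\varphi(x)=u(x)$, the function $\varphi_\rho$ that equals $\varphi$ in $B_\rho(x)$ and $u$ elsewhere satisfies $\cI\varphi_\rho(x)\le b$. The inequality $\cI u\ge b$ is defined symmetrically for bounded lower semicontinuous functions. For $b=0$ we speak of \emph{subsolutions} and \emph{supersolutions}. A \emph{solution} is both.
\end{defi}

The next lemma is the argument of \cite[Lemma 3.3]{CS09}.

\begin{lem}\label{lem:pointwise}
Let $\cI u\le b$ in $\Omega$, and let $x,\varphi$ be as above. Then $U(h)=u(x+h)-u(x)-\nabla\varphi(x)\cdot h$ belongs to $L^1(\nu)$, and $\cI(x,U)\le b$. The symmetric statement holds if $\cI u\ge b$.
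\end{lem}

\begin{proof}
The functions $U_r=\delta\varphi_r(x)\in L^1(\nu)$ decrease to $U$ as $r\downarrow0$. By \eqref{eq:mono} we have $\lambda\|U_\rho-U_r\|\le b-\cI(x,U_\rho)$ for $r<\rho$. Hence $U_r\to U$ in $L^1(\nu)$ by monotone convergence, and \eqref{eq:cont} gives the claim.
\end{proof}

\subsection{Poincar\'e-Friedrichs inequality}

In the following lemma $\|D\|$ takes the place of the energy.

\begin{lem}\label{lem:PF}
Let $\eps>0$ and let $U,V:\R^d\to\R$ be measurable functions with $U(0)=V(0)=0$ and
\[
U(h)-V(h')\le\frac{|h-h'|^2}{2\eps}\qquad\text{for all }h,h'\in\R^d .
\]
Then $D=V-U\ge0$. For every $n\in\mathbb N$ the function $D_n(h)=\sum_{l=1}^nD(lh/n)$ satisfies
\begin{equation}\label{eq:PF}
|U(h)|\le D_n(h)+\frac{|h|^2}{n\eps},\qquad \|D_n\|\le n\|D\| .
\end{equation}
\end{lem}

\begin{proof}
The choice $h'=h$ gives $D\ge0$. The assumption can be written as
\[
U(h)-U(h')\le D(h')+\frac{|h-h'|^2}{2\eps}.
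\]
Summing this along the chain $0,h/n,2h/n,\dots,h$, once in each direction, gives the first inequality. The second one follows from $\int D(th)\,\nu(\mathrm{d}h)=t^\alpha\|D\|$ for $t>0$.
\end{proof}

We also need to express the norm through approximation by affine functions, in the spirit of \cite{Dor85}. For $k\in\mathbb Z$ put
\[
\av{\Phi}_k=\fint_{B_{2^{-k}}}|\Phi(h)|\dd h,\qquad \vartheta_k(\Phi)=\min_{A\text{ affine}}\av{\Phi-A}_k .
\]

\begin{lem}\label{lem:affine}
For $\Phi\in L^1(\nu)$ we have $\|\Phi\|\asymp\sum_k2^{k\alpha}\av{\Phi}_k\le C\sum_k2^{k\alpha}\vartheta_k(\Phi)$.
\end{lem}

\begin{proof}
The first relation follows from Fubini's theorem. Let $A_l$ be a minimizer for $\vartheta_l=\vartheta_l(\Phi)$. Then $\av{A_l-A_{l+1}}_{l+1}\le C\vartheta_l$ and $\av{A_l}_l\le2\av{\Phi}_l\le C2^{-l\alpha}\|\Phi\|$. Every affine function satisfies $\av{A}_k\le C2^{l-k}\av{A}_l$ for $l\ge k$. Since $\alpha>1$, it follows that $\av{A_l}_k\to0$ as $l\to\infty$, and therefore
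\[
\av{\Phi}_k\le\vartheta_k+\sum_{l\ge k}\av{A_l-A_{l+1}}_k\le C\sum_{l\ge k}2^{l-k}\vartheta_l .
\]
Multiply by $2^{k\alpha}$ and sum over $k$, using $\alpha>1$ again.
\end{proof}

\section{Comparison principle}\label{sec:comparison}

\begin{thm}\label{thm:comparison}
Let $\Omega\subset\R^d$ be open and bounded. Assume \eqref{eq:E}, \eqref{eq:F} and \eqref{eq:H} with $\gamma>\gamma_*$. If $u$ is a subsolution and $v$ is a supersolution in $\Omega$, and $u\le v$ on $\complement\Omega$, then $u\le v$ in $\R^d$. In particular, \eqref{eq:D} has at most one solution.
\end{thm}

\begin{proof}
Let $|u|,|v|\le m$, and suppose that $M=\sup(u-v)>0$.

\step{1} \emph{A family of subsolutions.} Let $\eta\in(0,\frac12)$. We redefine $u=-m$ and $v=m$ outside a large closed ball. This preserves semicontinuity, the value of $M$ and the inequality on $\complement\Omega$. By \eqref{eq:cont}, the new functions satisfy $\cI u\le\eta$ and $\cI v\ge-\eta$ in $\Omega$ if the ball is large enough. Fix $\chi\in C_c^\infty(\R^d;\R^d)$ with $\chi(x)=x$ for $\dist(x,\Omega)\le2$. For $P=(q,\tau)\in\R^{d+1}$ with $|P|\le\eta$ put
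\[
u_P=(1+\tau)u+q\cdot\chi,\qquad M_P=\sup(u_P-v).
\]
By \eqref{eq:cont} and \eqref{eq:hom} there is $C_0$, independent of $\eta$, such that $|u_P-u|\le C_0\eta$ and $\cI u_P\le C_0\eta$ in $\Omega$. Let $c_0=\frac M2\nu(\{|h|>\diam\Omega\})$. We fix $\eta$ so small that $C_0\eta\le M/8$ and $(C_0+1)\eta\le\lambda c_0/4$. Then $M_P\ge7M/8$.

The function $u(x)-v(y)$ is upper semicontinuous, and it is nonpositive outside a compact set and for $x=y\notin\Omega$. Hence there is $r_0>0$ with $\omega(r_0)\le\lambda c_0/4$ and
\begin{equation}\label{eq:outside}
u_P(x)-v(y)\le M/4\qquad\text{if }|x-y|\le r_0\text{ and }(x,y)\notin\Omega\times\Omega .
\end{equation}
All constants below are independent of $P$.

\step{2} \emph{Doubling the variables.} Let $\varphi\ge0$ be continuous, with $\varphi(0)=0$ and $\varphi\ge3m$ outside $B_{r_0}$. Then $u_P(x)-v(y)-\varphi(x-y)$ attains its maximum at some point $(x,y)$. There $u_P(x)-v(y)\ge M_P$, and $z=x-y$ satisfies $|z|\le r_0$. Thus $x,y\in\Omega$ by \eqref{eq:outside}. Assume that $\varphi$ is $C^2$ near $z$. Put $p=\nabla\varphi(z)$ and
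\[
U(h)=u_P(x+h)-u_P(x)-p\cdot h,\qquad V(h)=v(y+h)-v(y)-p\cdot h,\qquad D=V-U .
\]
Maximality means that
\begin{equation}\label{eq:max}
U(h)-V(h')\le\delta\varphi(z,h-h')\qquad\text{for all }h,h' .
\end{equation}
In particular $D\ge0$. By \eqref{eq:outside} we have $D(h)\ge M/2$ for $|h|>\diam\Omega$, so $\|D\|\ge c_0$. Lemma~\ref{lem:pointwise} gives $U,V\in L^1(\nu)$, $\cI(x,U)\le C_0\eta$ and $\cI(y,V)\ge-\eta$. By \eqref{eq:mono} and \eqref{eq:cont},
\[
\lambda\|D\|\le\cI(y,U)-\cI(y,V)\le H|z|^\gamma\|U\|+\lambda c_0/2 .
\]
Consequently
\begin{equation}\label{eq:basic}
c_0\le\|D\|\le C|z|^\gamma\|U\| .
\end{equation}

\step{3} \emph{A H\"older bound.} We claim that for every $\sigma\in(0,1)$ there is $L$ such that
\begin{equation}\label{eq:holder}
u_P(x)-v(y)\le M_P+L|x-y|^\sigma\qquad\text{for all }x,y\in\R^d .
\end{equation}
We use the method of \cite{IL90,BCI11}. If \eqref{eq:holder} fails for a large $L$, then Step 2 applies to $\varphi=L|\cdot|^\sigma$, with $z\ne0$ and $L|z|^\sigma\le3m$. Write $\Theta=\delta\varphi(z)$. By scaling, $\|\Theta\|=CL|z|^{\sigma-\alpha}$. From \eqref{eq:max} we obtain $U(h)\le\Theta(h)$ and $V(h)\ge-\Theta(-h)$. Hence
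\[
D(h)\ge\big(\Theta(h)+\Theta(-h)\big)^-,\qquad \|U\|\le\|D\|+2\|\Theta\| .
\]
By strict concavity, $\Theta(h)+\Theta(-h)<0$ near $h=z/2$. Scaling therefore gives $\|D\|\ge cL|z|^{\sigma-\alpha}$, and so $\|U\|\le C\|D\|$ with $C$ independent of $L$. This contradicts \eqref{eq:basic} if $L$ is large.

\step{4} \emph{Quadratic penalization.} Fix $\mu\in(\gamma_*,\gamma)$, and then $\sigma<1$ so close to $1$ that $\gamma/(2-\sigma)>\mu$. For small $\eps>0$ we apply Step 2 to $\varphi=|\cdot|^2/(2\eps)$ and set
\[
r=\eps^{1/(2-\sigma)},\qquad n=\lceil\eps^{-\mu}\rceil .
\]
By \eqref{eq:max}, Lemma~\ref{lem:PF} applies to $U$ and $V$. By \eqref{eq:holder} we have $|z|^2/(2\eps)\le L|z|^\sigma$, that is, $|z|\le Cr$. Since $nr^\gamma\to0$ as $\eps\to0$, we obtain a contradiction to \eqref{eq:basic} if we find, for every small $\eps$, a parameter $P$ such that
\begin{equation}\label{eq:goal}
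\|U\|\le Cn\big(\|D\|+1\big)
\end{equation}
with $C$ independent of $\eps$. By \eqref{eq:gammastar} at least one of the following two cases occurs.

\step{5} \emph{The case $\mu>1-1/\alpha$.} Here any $P$ will do. From \eqref{eq:holder} and $u_P(x)-v(y)\ge M_P$ we get
\[
u_P(x+h)-u_P(x)\le L|z+h|^\sigma,\qquad v(y+h)-v(y)\ge-L|z-h|^\sigma .
\]
Moreover $|p|=|z|/\eps\le Cr^{\sigma-1}$. Hence $|U(h)|\le D(h)+Cr^{\sigma-1}|h|$ for $|h|\ge r$. We use this for $|h|\ge nr$ and \eqref{eq:PF} for $|h|<nr$. The result is
\[
\|U\|\le(n+1)\|D\|+Cn^{1-\alpha}r^{\sigma-\alpha}.
\]
If $\sigma$ was chosen close enough to $1$, then $(\alpha-\sigma)/(2-\sigma)<\alpha\mu$. Thus $r^{\sigma-\alpha}\le n^\alpha$, and \eqref{eq:goal} follows.

\step{6} \emph{The case $\mu>d/(2d+1)$.} Put
\[
v_\eps(\xi)=\inf_{\xi'}\Big\{v(\xi')+\frac{|\xi-\xi'|^2}{2\eps}\Big\},\qquad E_P=\sup(u_P-v_\eps)-(u_P-v_\eps)\ge0 .
\]
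The supremum is the maximum from Step 2. Taking $\xi'=y+h$ for $\xi=x+h$ shows that
\begin{equation}\label{eq:ED}
E_P(x+h)\le D(h).
\end{equation}
For $k\ge0$ let $\mathcal B_k$ consist of the balls of radius $2^{1-k}$ centred at the points of a maximal $2^{-k}$-separated subset of $\Omega$. There are at most $C2^{kd}$ of them. For $B\in\mathcal B_k$ let $\vartheta(B)$ be the minimum of $\fint_B|u-A|$ over all affine functions $A$.

Suppose that $\vartheta(B)>0$ and $t>0$, and consider the closed set $S=\{|P|\le\eta:\fint_BE_P\le t\}$. On $B$ we have
\[
E_{P'}(\xi)-E_P(\xi)=(\tau-\tau')u(\xi)+(q-q')\cdot\xi+\text{const}.
\]
For $P,P'\in S$ the mean of the modulus of this function is at most $2t$. Hence $|\tau-\tau'|\le2t/\vartheta(B)$, and $|q-q'|\le C2^kt$ if $\tau=\tau'$. By Fubini's theorem,
\[
|S|\le C2^{kd}t^{d+1}/\vartheta(B).
\]
Let $k_0=\lceil(2-\alpha)^{-1}\log_2(1/\eps)\rceil$ and define $t$ by $t^{d+1}=k_0^{-2}4^{-kd}\vartheta(B)$. The sets $S$ that belong to the balls in $\mathcal B_0,\dots,\mathcal B_{k_0}$ then have total measure at most $C/k_0$. For small $\eps$ we can therefore choose $|P|\le\eta$ outside all of them. This means that
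\[
\vartheta(B)\le k_0^2\,4^{kd}\Big(\fint_BE_P\Big)^{d+1}\qquad\text{for all }B\in\mathcal B_k,\ 0\le k\le k_0 .
\]

Let $x,U,D$ correspond to this $P$, and write $\vartheta_k=\vartheta_k(U)$. For $0\le k\le k_0$ there is $B\in\mathcal B_k$ with $B_{2^{-k}}(x)\subset B\subset B_{2^{2-k}}(x)$. On $B_{2^{-k}}$ the function $U$ differs from $(1+\tau)u(x+\cdot)$ by an affine function. Together with \eqref{eq:ED} this gives
\begin{equation}\label{eq:theta1}
\vartheta_k\le Ck_0^2\,4^{kd}\av{D}_{k-2}^{d+1}\qquad(0\le k\le k_0).
\end{equation}
On the other hand, \eqref{eq:PF} gives
\begin{equation}\label{eq:theta2}
\vartheta_k\le\av{D_n}_k+\frac{4^{-k}}{n\eps}\qquad(k\in\mathbb Z).
\end{equation}
If $0\le k\le k_0$ and $\vartheta_k>2\av{D_n}_k$, then $\vartheta_k\le2\cdot4^{-k}/(n\eps)$. We multiply the $d$-th power of this inequality by \eqref{eq:theta1} and find, for small $\eps$,
\[
\vartheta_k^{d+1}\le Ck_0^2(n\eps)^{-d}\av{D}_{k-2}^{d+1}\le n^{d+1}\av{D}_{k-2}^{d+1},
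\]
because $(2d+1)\mu>d$. So $\vartheta_k\le2\av{D_n}_k+n\av{D}_{k-2}$ for all $0\le k\le k_0$. For $k>k_0$ we use \eqref{eq:theta2} and $\sum_{k>k_0}2^{k\alpha}4^{-k}\le C\eps$. For $k<0$ we have $\vartheta_k\le C$, since $u_P$ is bounded. Lemma~\ref{lem:affine} now yields
\[
\|U\|\le C\big(\|D_n\|+n\|D\|+1\big),
\]
which implies \eqref{eq:goal}.
\end{proof}

\section{Non-uniqueness}\label{sec:counter}

The goal of this section is to show that $\gamma_*$ cannot be lowered, for any $d\ge1$ and any $\alpha\in(1,2)$.

\begin{thm}\label{thm:counter}
Let $0<\gamma<\gamma_*$ and let $\Omega$ be a ball. There are kernels $a^{ij}$ that satisfy \eqref{eq:E} and \eqref{eq:H} for some $\lambda,\Lambda,H$, and there is $g\in C_c^\infty(\R^d)$, such that \eqref{eq:D} with $f^{ij}=0$ has two different solutions $u_0,u_1\in C^1(\R^d)$.
\end{thm}

Put $\theta=\gamma/(1-\gamma)$. The condition $\gamma<\gamma_*$ is equivalent to $\theta<\min\{\alpha-1,d/(d+1)\}$. We can therefore fix $\beta,\kappa,\mu$ with
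\[
1<\beta,\qquad \kappa=\beta+\theta<\alpha,\qquad \kappa-1<\mu<\frac d{d+1}.
\]
We build $u_0$ from a function $v$ that oscillates with order $\beta$ at each point of a Cantor set $\Sigma$. No test function can touch it there. We build $u_1-u_0$ from a function $w$ that attains its maximum only on $\Sigma$.

\subsection{Two self-similar functions}

Fix an odd function $m\in C_c^\infty(B_1)$ with $\max m=1$ and a vector $e$ with $|e|=10$. Let $R=200|B_1|/\|m\|_{L^1}\ge200$. The parameter $Q$ below will be chosen large.

We choose finitely many points $X_i=(x_i,y_i)$ in the unit ball of $\R^d\times\R$ such that
\begin{equation}\label{eq:net}
|x_i-x_j|\ge8R/Q\ \text{ for }i\ne j,\qquad \min_i|X_i+P|\le Q^{-\mu}\ \text{ for all }P\in\R^{d+1},\ |P|\le\tfrac12 .
\end{equation}
To do so, take the cubes of a grid of mesh $Q^{-\mu}/(d+1)$ that meet $\{|P|\le\frac12\}$. Over each base cube in $\R^d$ lie at most $CQ^\mu$ of them, while the base cube contains at least $cQ^{d(1-\mu)}$ points of $(8R/Q)\mathbb Z^d$. As $d(1-\mu)>\mu$, we can pick one point $X_i$ in each cube so that the $x_i$ are distinct lattice points.

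Let $S_ix=Q(x-x_i)$, $Z_i=S_i^{-1}(\overline B_R)$ and $Z_i^*=S_i^{-1}(\overline B_{2R})$. For large $Q$ the balls $S_i^{-1}(\overline B_{3R})$ are disjoint subsets of $B_2$. Take $\zeta_k\in C_c^\infty(B_{(k+1)R})$, $k=1,2$, with $0\le\zeta_k\le1$ and $\zeta_k=1$ on $B_{kR}$. Define
\begin{align*}
\psi(x)&=R\,m\big(Q^2(x-e)\big)+\sum_iy_i\,\zeta_2(S_ix),\\
\phi(x)&=\sum_i\big(2-\tfrac12|X_i|^2-x_i\cdot(x-x_i)\big)\,\zeta_1(S_ix).
\end{align*}
Write $\ell_n=Q^{-n}$. For a word $I=(i_1,\dots,i_n)$ of length $|I|=n\ge0$ put
\[
S_I=S_{i_n}\circ\dots\circ S_{i_1},\qquad Z_I=S_I^{-1}(\overline B_R),\qquad \tau_I=-\sum_{k=1}^n\ell_{k-1}^\theta\,y_{i_k}.
\]
We call $Z_I$ a \emph{cell of generation $n$}. We assume $Q^\theta\ge2$, so that $|\tau_I-\tau_J|\le2\ell_{|I|}^\theta$ if $Z_J\subset Z_I$. In particular $|\tau_J|\le2$. The Cantor set is $\Sigma=\bigcap_n\bigcup_{|I|=n}Z_I$. The \emph{depth} of $x\in\overline B_R\setminus\Sigma$ is the largest generation of a cell that contains $x$. A point of depth $n$ satisfies $\dist(x,\Sigma)\asymp\ell_n$, with constants depending on $Q$. Finally, set
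\[
v=\sum_I\ell_{|I|}^\beta\,\psi\circ S_I,\qquad w=\sum_I\big(\ell_{|I|}^\kappa\,\phi+\tau_I\ell_{|I|}^\beta\,\psi\big)\circ S_I .
\]
Then $v=\psi+Q^{-\beta}\sum_iv\circ S_i$ and $w=\phi+\sum_i(Q^{-\kappa}w-y_iQ^{-\beta}v)\circ S_i$. On each $Z_i$ the function $\psi$ is constant and $\phi$ is affine. Hence, on a cell $Z_I$ of generation $n$,
\begin{equation}\label{eq:self}
v=\text{const}+\ell_n^\beta\,v\circ S_I,\qquad w=\text{affine}+\big(\ell_n^\kappa w+\tau_I\ell_n^\beta v\big)\circ S_I .
\end{equation}

In both series the terms with $|I|=n$ have disjoint supports within distance $13\ell_n$ of $\Sigma$, and their derivatives of order $k$ are bounded by $C_{k,Q}\,\ell_n^{\beta-k}$. Thus $v$ and $w$ are supported in $B_{11}$ and smooth outside $\Sigma$, and
\begin{equation}\label{eq:reg}
v,w\in C^{1,\beta-1}(\R^d),\qquad |D^kv|+|D^kw|\le C_Q\dist(\cdot,\Sigma)^{\beta-k}\quad(k=2,3).
\end{equation}
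The functions $v-\psi$ and $w-\phi$ are supported in $\bigcup Z_i$ and are of size $O(Q^{-\beta})$. Moreover $|\nabla(v-\psi)|=O(Q^{3-\beta})$, and $|\nabla\psi|=O(Q)$ in $B_2$. For large $Q$ we therefore have
\begin{gather}
|v|\le R\ \text{ in }\R^d,\qquad |v|\le2\ \text{ and }\ |\nabla v|\le Q^2\ \text{ in }B_2,\label{eq:vb}\\
0\le w\le3\ \text{ in }\R^d,\qquad w\ge1\ \text{ in }\textstyle\bigcup Z_i,\qquad w=0\ \text{ outside }\bigcup Z_i^*.\label{eq:wb}
\end{gather}

\begin{lem}\label{lem:extrema}
If $Q$ is large enough, then the following holds.
\begin{enumerate}
\item[(i)] The function $w$ attains its maximum only on $\Sigma$.
\item[(ii)] If $(s,t)\in\R^2\setminus\{0\}$ and $q\in\R^d$, then $sw+tv-q\cdot x$ attains neither its maximum nor its minimum over $\overline B_R$ at a point of $\bigcup Z_i\setminus\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Gamma(x)=(x,v(x))$ and $w_P=w-P\cdot\Gamma$ for $P=(q,\tau)\in\R^{d+1}$. Maxima and minima are taken over $\overline B_R$. We have $|\Gamma|\le3$ on $B_2$ and $|\Gamma|\le3R$ on $\overline B_{2R}$. The set $\Gamma(\overline B_R\setminus B_2)$ contains $\partial B_R\times\{0\}$, and it contains points $(x,R)$ and $(x',-R)$ with $|x|,|x'|\le11$. Since $\max\{R|q|,R|\tau|-11|q|\}\ge10|P|$, it follows that
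\begin{equation}\label{eq:corner}
\text{$P\cdot\Gamma$ takes values $\ge10|P|$ and values $\le-10|P|$ on $\overline B_R\setminus B_2$, where $w=0$.}
\end{equation}
This proves (ii) for $s=0$. It also shows that $w_P$ has no minimum in $\bigcup Z_i$, where $w_P\ge1-3|P|$. Both assertions thus follow from this claim: \emph{if $w_P$ attains its maximum at $x\in Z_i^*$, then $x\in\Sigma$.}

Let $x$ be such a point. By \eqref{eq:corner} we have $10|P|\le w_P(x)\le3+3|P|$, so $|P|\le\frac12$. For any $j$ and $\xi\in\overline B_{2R}$ the definitions give $\Gamma(S_j^{-1}\xi)=X_j+(\xi/Q,Q^{-\beta}v(\xi))$ and
\begin{equation}\label{eq:renorm}
w_P(S_j^{-1}\xi)\le2+\tfrac12|P|^2-\tfrac12|X_j+P|^2+Q^{-\kappa}w_{P_j}(\xi),
\end{equation}
with equality for $\xi\in\overline B_R$. Here $P_j=\big(Q^{\kappa-1}(x_j+q),\,Q^{\kappa-\beta}(y_j+\tau)\big)$. By \eqref{eq:net} there is $j$ with $|X_j+P|\le Q^{-\mu}$, and $\max w_{P_j}\ge0$ by \eqref{eq:corner}. We compare $w_P(x)$ with the maximum of $w_P$ over this $Z_j$. With $\Delta=|X_i+P|$ we have $|P_i|\le Q^{\kappa-1}\Delta$ and obtain
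\[
\tfrac12\Delta^2\le\tfrac12Q^{-2\mu}+Q^{-\kappa}\big(3+3R|P_i|\big)\le\tfrac12Q^{-2\mu}+3Q^{-\kappa}+3R\Delta/Q .
\]
Hence $|P_i|\le CQ^{\kappa-1}(Q^{-\mu}+Q^{-\kappa/2})$ with $C$ independent of $Q$. As $\mu>\kappa-1$ and $\kappa<2$, this gives $|P_i|\le1/(4R)$ for large $Q$.

By \eqref{eq:renorm} and its equality case, the point $\xi=S_ix$ satisfies
\[
w_{P_i}(\xi)\ge\max w_{P_i}\ge1-3|P_i|>\tfrac34 .
\]
On $\overline B_{2R}\setminus\bigcup Z_j^*$ we have $w_{P_i}\le3R|P_i|\le\frac34$. So $\xi$ lies in some $Z_j^*$ and is a maximum point of $w_{P_i}$. In particular $x\in Z_i$. We can now repeat the argument with $(P_i,\xi)$ in place of $(P,x)$. By induction, $x$ lies in a cell of every generation.
\end{proof}

From now on $Q$ is fixed, and constants may depend on it.

\subsection{Balanced increments}

We call $T\in L^1(\nu)$ \emph{$K$-balanced} if $\|T\|\le K\|T^+\|$ and $\|T\|\le K\|T^-\|$. If $x$ has depth $n\ge1$, we put $\tau(x)=\tau_I$, where $Z_I$ is the cell of generation $n-1$ that contains $x$.

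\begin{lem}\label{lem:one}
Let $x$ have depth $n\ge1$ and let $s,t\in\R$. Put $T=\delta(sw+tv)(x)$ and $N=|s|\ell_n^{\kappa-\alpha}+|t+s\tau(x)|\ell_n^{\beta-\alpha}$. Then
\[
\|T\|\le CN,\qquad \int_{\{|x+h|\le R\}}T^\pm\dd\nu\ge cN .
\]
\end{lem}

\begin{proof}
By \eqref{eq:reg} we have $|\delta v(x,h)|\le C\min\{\ell_n^{\beta-2}|h|^2,|h|^\beta\}$, so $\|\delta v(x)\|\le C\ell_n^{\beta-\alpha}$. Let $\tilde w=w-\tau(x)v$, and let $Z_I\ni x$ be of generation $k\le n-1$. Then $B_{\ell_k}(x)\subset Z_I$, and by \eqref{eq:self}
\[
\tilde w=\text{affine}+\ell_k^\kappa(w+\tau'v)\circ S_I\quad\text{on }Z_I,\qquad |\tau'|\le2 .
\]
Hence $|\delta\tilde w(x,h)|\le C\ell_k^{\kappa-1}|h|$ for $|h|\le\ell_k$, and for all $h$ if $k=0$. If $k=n-1$, then $S_Ix$ has depth $1$, and \eqref{eq:reg} gives $|\delta\tilde w(x,h)|\le C\ell_n^{\kappa-2}|h|^2$ for $|h|\le\ell_n$. Altogether $|\delta\tilde w(x,h)|\le C\min\{\ell_n^{\kappa-2}|h|^2,|h|^\kappa\}$, so $\|\delta\tilde w(x)\|\le C\ell_n^{\kappa-\alpha}$. This proves the upper bound.

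By \eqref{eq:self} it suffices to prove the lower bound for $n=1$, and we may assume $s^2+t^2=1$. The points of depth $1$ lie in a compact subset of $\bigcup Z_i\setminus\Sigma$. For $x$ in this subset both integrals are positive by Lemma~\ref{lem:extrema}(ii). They are lower semicontinuous in $(x,s,t)$ by Fatou's lemma, so they have a positive lower bound.
\end{proof}

\begin{lem}\label{lem:two}
There is $K$ such that $T=s\,\delta v(x)-t\,\delta v(y)$ is $K$-balanced for all $s,t\ge0$ and all $x,y$ of depth at least $1$.
\end{lem}

\begin{proof}
Write $\Delta(x,y)=|s-t|+\min\{s,t\}|x-y|$.

\step{1} We show that
\begin{equation}\label{eq:marker}
\int_{\{7<|h|<13\}}T^\pm\dd\nu\ge c\,\Delta(x,y).
\end{equation}
For this we may assume $s=1\ge t$. Put $z=Q^2(y-x)$ and $\Delta'=1-t+t\min\{1,|z|\}$. Since $x,y\in B_2$, we have $\Delta'\ge\Delta(x,y)/4$, and $|v(x)-tv(y)|\le4\Delta'$ by \eqref{eq:vb}. For $h\in B_3(e)$,
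\begin{equation}\label{eq:even}
T(h)+T(-h)=R\,f\big(Q^2(x+h-e)\big)-2\big(v(x)-tv(y)\big),\qquad f=m-t\,m(\cdot+z),
\end{equation}
and the first term on the right is supported in $B_3(e)$. A chain of $\lceil2/|z|\rceil$ translations by $z$ moves $B_1$ off itself. Hence $\|m-m(\cdot+z)\|_{L^1}\ge\frac23\min\{1,|z|\}\|m\|_{L^1}$. We also have
\[
(1-t)\|m\|_{L^1}\le\|f\|_{L^1},\qquad t\|m-m(\cdot+z)\|_{L^1}\le2\|f\|_{L^1},
\]
and thus $\Delta'\|m\|_{L^1}\le4\|f\|_{L^1}$. As $\int f=0$, the choice of $R$ gives $R\int f^\pm\ge25|B_1|\Delta'$. The support of $f$ has measure at most $2|B_1|$. On this support, the positive and the negative part of $Rf-2(v(x)-tv(y))$ therefore both have integral at least $9|B_1|\Delta'$. By \eqref{eq:even} this proves \eqref{eq:marker}.

\step{2} Let $x$ and $y$ have depths $n$ and $n'$, where without loss of generality $n\ge n'$. For $k<n'$ let $\xi_k=S_Ix$ and $\xi_k'=S_Jy$, where $Z_I\ni x$ and $Z_J\ni y$ are of generation $k$. Put $\Delta_k=\Delta(\xi_k,\xi_k')$. The annuli $\{7\ell_k<|h|<13\ell_k\}$ are disjoint, so \eqref{eq:self} and \eqref{eq:marker} give
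\begin{equation}\label{eq:lower}
\|T^\pm\|\ge c\sum_{k<n'}\ell_k^{\beta-\alpha}\Delta_k .
\end{equation}

Suppose first that $n\le n'+1$. Let $G(h)=sv(x+h)-tv(y+h)$, so that $T=\delta G(0)$. Since $v$ is bounded and Lipschitz, \eqref{eq:self} gives $|G(h)-G(0)|\le C\ell_k^\beta\Delta_k$ for $|h|\le\ell_k$ and $k<n'$. For $k=0$ this holds for all $h$. For $k=n'-1$ the points $\xi_k,\xi_k'$ have depth at most $2$. For this $k$, \eqref{eq:reg} gives
\[
|\nabla G(0)|\le C\ell_k^{\beta-1}\Delta_k,\qquad |D^2G(h)|\le C\ell_k^{\beta-2}\Delta_k\quad\text{for }|h|\le c\,\ell_k .
\]
Integrating these bounds yields $\|T\|\le C\sum_{k<n'}\ell_k^{\beta-\alpha}\Delta_k$. In view of \eqref{eq:lower}, the assertion follows.

Now suppose that $n\ge n'+2$, and let $k=n'-1$. Then $\xi_k'$ has depth $1$ and $\xi_k$ has depth at least $3$. Thus $|\xi_k-\xi_k'|\ge c$ and $\Delta_k\ge ct$. By \eqref{eq:lower} and Lemma~\ref{lem:one}, $t\|\delta v(y)\|\le C\|T^\pm\|$. By Lemma~\ref{lem:one} again,
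\[
s\|\delta v(x)\|\le Cs\|\delta v(x)^\pm\|\le C\big(\|T^\pm\|+t\|\delta v(y)\|\big)\le C\|T^\pm\| .
\]
Adding the two estimates completes the proof.
\end{proof}

\subsection{Construction of the solutions and of the operator}

The assertion of Theorem~\ref{thm:counter} is invariant under translations and dilations, so we may take $\Omega=B_{5R}$. Fix $e'$ with $|e'|=3R$ and put
\[
\bar v=v+v(\cdot-e'),\qquad \bar w=w-w(\cdot-e'),\qquad \bar\Sigma=\Sigma\cup(\Sigma+e'),\qquad \rho=\min\{1,\dist(\cdot,\bar\Sigma)\}.
\]
Let $Y$ be the closure of $\Omega\setminus\bigcup_i(Z_i\cup(Z_i+e'))$. This is a compact set disjoint from $\bar\Sigma$. By Lemma~\ref{lem:extrema}(i) and $w\ge0$, the function $\bar w$ attains its maximum and its minimum only on $\bar\Sigma$. Hence there is $\eta>0$ such that for $|\tau|\le\eta$ the extrema of $\bar w+\tau\bar v$ over $\overline\Omega$ are not attained in $Y$. Choose $g\in C_c^\infty(\R^d\setminus\overline\Omega)$ such that $\max g$ and $-\min g$ exceed $R+3/\eta$. We define
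\[
u_0=\bar v+g,\qquad u_1=u_0+\tfrac14\bar w .
\]
These two functions are different, and both equal $g$ on $\complement\Omega$.

\begin{lem}\label{lem:pair}
There is $K$ with the following properties.
\begin{enumerate}
\item[(i)] For $x\in\Omega\setminus\bar\Sigma$, every linear combination of $\delta u_0(x)$ and $\delta u_1(x)$ is $K$-balanced, and $\|\delta u_k(x)\|\asymp\rho(x)^{\beta-\alpha}$ for $k=0,1$.
\item[(ii)] Let $x,y\in\Omega\setminus\bar\Sigma$, $k,l\in\{0,1\}$, $\Phi=\delta u_k(x)$ and $\Psi=\delta u_l(y)$. For all $s,t\ge0$ there is a $K$-balanced function $T$ such that
\[
\|s\Phi-t\Psi-T\|\le K|x-y|^\gamma\big(s\|\Phi\|+t\|\Psi\|\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $(s,t)\ne0$ the function $s\bar w+tu_0$ has no global extremum in $Y$. This follows from the choice of $\eta$ if $|t|\le\eta|s|$, and from the choice of $g$ otherwise. A bounded function can lie on one side of a tangent plane only at a global extremum. So $\delta(s\bar w+tu_0)(x)$ takes both signs for $x\in Y$, and (i) holds on $Y$ by compactness.

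For $x\in Z_i$ we use Lemma~\ref{lem:one}. The difference between $s\bar w+tu_0$ and $sw+tv$ vanishes on $\overline B_R$. It does not affect the lower bound in that lemma, and it changes the norm by at most $C(|s|+|t|)\le CN$. Since $|\tau(x)|\le2$, we also obtain the stated size of $\delta u_k(x)$, and
\begin{equation}\label{eq:leading}
\|\delta u_k(x)-b\,\delta v(x)\|\le C\rho(x)^\theta\|\delta u_k(x)\|,\qquad b=1+\tfrac k4\tau(x)\ge\tfrac12 .
\end{equation}
For $x\in Z_i+e'$ the same holds after a translation, with $-w$ in place of $w$.

(ii) By symmetry we may assume $\rho(x)\ge\rho(y)$. Note that $(1+\theta)(1-\gamma)=1$ and $(1+\theta)\gamma=\theta$.

First let $|x-y|\le\frac12\rho(x)^{1+\theta}$. We take $T=s\,\delta u_k(x)-t\,\delta u_l(x)$, which is balanced by (i). On the segment from $x$ to $y$ we have $\rho\asymp\rho(x)$, and by \eqref{eq:reg} every point $\xi$ of it satisfies
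\[
|\nabla u_l(\xi+h)-\nabla u_l(\xi)-D^2u_l(\xi)h|\le C\min\{\rho(x)^{\beta-3}|h|^2,\ \rho(x)^{\beta-2}|h|\}.
\]
The left-hand side is $|\nabla_\xi\,\delta u_l(\xi,h)|$. Integration gives
\[
\|\delta u_l(x)-\Psi\|\le C\frac{|x-y|}{\rho(x)}\,\rho(x)^{\beta-\alpha}\le C|x-y|^\gamma\|\Psi\| .
\]

Now let $|x-y|>\frac12\rho(x)^{1+\theta}$. Then $\rho(y)^\theta\le\rho(x)^\theta\le2|x-y|^\gamma$. If $|x-y|$ exceeds a small constant, we take $T=0$. Otherwise $\rho(x)$ and $\rho(y)$ are small too, so $x$ and $y$ both lie in $\bigcup Z_i$ or both lie in $\bigcup(Z_i+e')$. The assertion then follows from \eqref{eq:leading} and Lemma~\ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Both indices of the operator range over $(\Omega\setminus\bar\Sigma)\times\{0,1\}$. Let $i=(x,k)$ and $j=(y,l)$, let $\Phi,\Psi$ be as in Lemma~\ref{lem:pair}(ii), and put $\eps=K^2|x-y|^\gamma$. Let $\mathcal A$ be the set of measurable functions $a:\R^d\to[1,K]$, and write $(a,T)=\int aT\dd\nu$. If $T$ is $K$-balanced, then
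\[
\min_{a\in\mathcal A}(a,T)=\|T^+\|-K\|T^-\|\le0 .
\]
Hence $\min_{a\in\mathcal A}(a,s\Phi-t\Psi)\le\eps(s\|\Phi\|+t\|\Psi\|)$ for all $s,t\ge0$. This says that the compact convex set
\[
\big\{\big(\eps\|\Phi\|-(a,\Phi),\ \eps\|\Psi\|+(a,\Psi)\big):a\in\mathcal A\big\}\subset\R^2
\]
cannot be strictly separated from $[0,\infty)^2$. So both coordinates are nonnegative for some $a\in\mathcal A$. If $\eps\le\frac12$, we put $a'=a-\eps\sgn\Phi$ and $a''=a+\eps\sgn\Psi$. Then
\begin{equation}\label{eq:signs}
(a',\Phi)\le0\le(a'',\Psi).
\end{equation}
If $\eps>\frac12$, we choose any $a',a''\in\mathcal A$ that satisfy \eqref{eq:signs}, which is possible by Lemma~\ref{lem:pair}(i). In both cases $|a'-a''|\le2K\eps$. Define
\[
a^{ij}(\xi,h)=a'(h)+\big(a''(h)-a'(h)\big)\min\Big\{1,\frac{|\xi-x|}{|y-x|}\Big\},
\]
and $a^{ij}=a'=a''$ if $x=y$. These kernels satisfy \eqref{eq:E} and \eqref{eq:H} with $\lambda=\frac12$, $\Lambda=K+\frac12$ and $H=2K^3$. By \eqref{eq:signs},
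\[
\cL^{ij}u_k(x)\ge0\ge\cL^{ij}u_l(y).
\]

Let $x\in\Omega\setminus\bar\Sigma$. Choosing $i=(x,k)$ shows that $\cI u_k(x)\ge0$. Choosing $j=(x,k)$ for each $i$ shows that $\cI u_k(x)\le0$. Thus $u_0$ and $u_1$ solve the equation classically in $\Omega\setminus\bar\Sigma$, and by \eqref{eq:mono} also in the viscosity sense.

Finally, let $x\in\Sigma$, and let $Z_I\ni x$ be of generation $n$. Choose $h_\pm$ with $v(S_I(x+h_\pm))=\pm R$. Then $|h_\pm|\le13\ell_n$ and $v(S_I(x-h_\pm))=0$. By \eqref{eq:self},
\[
u_k(x+h_\pm)+u_k(x-h_\pm)-2u_k(x)=\ell_n^\beta\big(1+\tfrac k4\tau_I\big)\big(\pm R-2v(S_Ix)\big)+O(\ell_n^\kappa).
\]
Divided by $\ell_n^2$, this tends to $\pm\infty$ as $n\to\infty$. Hence no $C^2$ function touches $u_k$ at $x$ from above or from below. The same holds on $\Sigma+e'$. So $u_0$ and $u_1$ are solutions in all of $\Omega$.
\end{proof}

\section{Second order problem}\label{sec:local}

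The idea of Step 6 in Section~\ref{sec:comparison} also applies to \eqref{eq:local}, where it takes a simpler form.

\begin{thm}\label{thm:local}
Let $\Omega\subset\R^d$ be open and bounded, and assume \eqref{eq:F}. Let the $A^{ij}(x)$ be symmetric matrices with eigenvalues in $[\lambda,\Lambda]$ such that $|A^{ij}(x)-A^{ij}(y)|\le H|x-y|^\gamma$ for some $\gamma>d/(2d+1)$. Then \eqref{eq:local} has at most one viscosity solution in $C(\overline\Omega)$.
\end{thm}

\begin{proof}
Write the equation as $F(x,D^2u)=0$, and let $|X|$ denote the Frobenius norm. Solutions are locally Lipschitz continuous \cite[Section VII]{IL90}. Suppose that $u$ and $v$ are solutions with $\max(u-v)>0$. We add to $u$ a small positive multiple of $|x|^2-\sup_\Omega|x|^2$. Then $F(x,D^2u)\le-c_0<0$, while still $u\le v$ on $\partial\Omega$ and $\max(u-v)>0$.

Let $u^\eps(x)=\max_{x'\in\overline\Omega}\{u(x')-|x-x'|^2/(2\eps)\}$, and let $v_\eps$ be the corresponding inf-convolution. If $\eta$ and $\eps$ are small and $|\tau|,|q|\le\eta$, then all maximum points of the semiconvex function $(1+\tau)u^\eps-v_\eps+q\cdot x$ on $\overline\Omega$ lie in a fixed compact subset of $\Omega$. For given $\tau$ and varying $q$, let $E_\tau$ be the set of those maximum points at which $X=D^2u^\eps$ and $Y=D^2v_\eps$ exist. Put $Z_\tau=(1+\tau)X-Y$. Alexandrov's theorem and the area formula give, as in the proof of the Alexandrov-Bakelman-Pucci estimate,
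\begin{equation}\label{eq:area}
|B_\eta|\le\int_{E_\tau}|\det Z_\tau|\dd x .
\end{equation}

Let $x\in E_\tau$. Then $Z_\tau\le0$ and $\eps X\le2$. The values $u^\eps(x)$ and $v_\eps(x)$ are attained at points $x'$ and $y'$ within distance $C\eps$ of $x$, and $F(y',Y)\ge0$. In the inequality
\[
u(x'+h)\le u^\eps(x+h')+\frac{|x'+h-x-h'|^2}{2\eps}
\]
we choose $h'=h-\frac\eps3Xh$. The right-hand side then has a second order expansion at $h=0$ with Hessian
\[
X-\tfrac23\eps X^2+\tfrac19\eps^2X^3+\tfrac19\eps X^2\le X-\tfrac13\eps X^2 .
\]
Hence $F(x',X-\frac\eps3X^2)\le-c_0$, and so $F(x',X)\le-c_0-\frac{\lambda\eps}3|X|^2$. On the other hand,
\[
\lambda|Z_\tau|\le F\big(y',(1+\tau)X\big)\le(1+\tau)F(x',X)+C\eps^\gamma|X|+H\eta+\omega(C\eps).
\]
We fix $\eta$ small in terms of $c_0$. For all small $\eps$ it follows that
\[
1+|Z_\tau|+\eps|X|^2\le C_1\eps^\gamma|X|\qquad\text{on }E_\tau .
\]
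This has two consequences. First, $|Z_\tau|\le C_1^2\eps^{2\gamma-1}$, so $|E_\tau|\ge c\,\eps^{d(1-2\gamma)}$ by \eqref{eq:area}. Second, at a point of $E_\tau\cap E_{\tau'}$ we have $X\ne0$ and
\[
|\tau-\tau'|\,|X|=|Z_\tau-Z_{\tau'}|\le2C_1\eps^\gamma|X| .
\]
Thus at least $c\,\eps^{-\gamma}$ of the sets $E_\tau$ are pairwise disjoint. We conclude that $|\Omega|\ge c\,\eps^{d-(2d+1)\gamma}$, which is false for small $\eps$.
\end{proof}

\section{Examples of exponents}\label{sec:examples}

The table compares $\gamma_*$ with the exponent $\alpha-1$ given by the direct estimate.

\begin{center}
\begin{tabular}{lcccc}
\toprule
 & $\alpha=5/4$ & $\alpha=3/2$ & $\alpha=7/4$ & $\alpha\to2$\\
\midrule
$\alpha-1$ & $1/4$ & $1/2$ & $3/4$ & $1$\\
$\gamma_*$ for $d=1$ & $1/5$ & $1/3$ & $1/3$ & $1/3$\\
$\gamma_*$ for $d=2$ & $1/5$ & $1/3$ & $2/5$ & $2/5$\\
$\gamma_*$ for $d=3$ & $1/5$ & $1/3$ & $3/7$ & $3/7$\\
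\bottomrule
\end{tabular}
\end{center}

Three questions are not answered here. We do not decide the borderline case $\gamma=\gamma_*$. The kernels in Theorem~\ref{thm:counter} need not be even in $h$, and we do not know whether even kernels have the same threshold. Finally, we do not know whether the exponent in Theorem~\ref{thm:local} is optimal.

\subsection*{Index of conditions}
Problem \eqref{eq:D} is stated on p.~\pageref{eq:D}. Conditions \eqref{eq:E}, \eqref{eq:H} and \eqref{eq:F} are on p.~\pageref{eq:E}.

\end{document}
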